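\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand{\ve}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\newcommand{\cR}{\mathcal R}
\newcommand{\cM}{\mathcal M}
\newcommand{\cB}{\mathcal B}

\title[Local energy of water waves of large amplitude]
{Estimate for the local energy of nonlinear water waves of large amplitude}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider fully nonlinear gravity and capillary-gravity waves on deep water.
A Morawetz inequality was known for small two-dimensional waves. We prove it for waves
of any size whose inclination does not exceed $41.8^\circ$, and obtain decay of the local
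energy in three dimensions for inclinations below $30^\circ$. In two dimensions with
surface tension, no bound on the inclination is needed if the energy is small.
In particular, there are no localized standing waves in these classes.
\end{abstract}

\maketitle

\section{\bf Introduction}

\subsection{Boundary value problem}
Let water of infinite depth occupy the domain
$$\Omega(t)=\{(x,y)\in\R^d\times\R:\ y<\eta(t,x)\},\qquad d=1\ \text{or}\ d=2.$$
The velocity potential $\phi$ is harmonic in $\Omega(t)$ and has finite Dirichlet
integral. We denote its trace on the free surface by $\psi$ and put
$$\nabla\phi=(u,v),\quad u=\nabla_x\phi,\quad v=\phi_y,\qquad
J=(1+|\nabla\eta|^2)^{1/2},\quad \nu=J^{-1}\nabla\eta .$$
The kinematic and dynamic conditions are
\begin{equation}\label{ww}
\eta_t=G,\qquad \psi_t=-N-g\eta+\sigma\dv\nu ,
\end{equation}
where
$$G=(v-u\cdot\nabla\eta)\big|_{y=\eta},\qquad
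N=\Big(\tfrac12(|u|^2-v^2)+v\,u\cdot\nabla\eta\Big)\Big|_{y=\eta}.$$
Here $\sigma\ge0$ is the surface tension, and $g>0$ except in one case of
Corollary~\ref{cor}. By a solution on $[0,T]$ we mean a pair
$$\eta\in C([0,T];H^4(\R^d)),\qquad \psi\in C([0,T];\dot H^{1/2}\cap\dot H^4(\R^d))$$
satisfying \eqref{ww}; see \cite{La} for this formulation. The smoothness serves only to
justify integrations by parts. The energy
$$E=\int_{\R^d}e\,dx,\qquad e=k+\tfrac12g\eta^2+\sigma(J-1),\qquad
k=\frac12\int_{-\infty}^{\eta}|\nabla\phi|^2dy,$$
does not depend on $t$.

In the linear theory the energy leaves every bounded region. The problem we address is
whether this remains true for nonlinear waves, or whether a wave can hold its energy in
place, as a localized standing wave would.

The strongest results known to us are the Morawetz inequalities of Alazard, Ifrim and
Tataru \cite{AIT1,AIT2}. For $d=1$, $\sigma=0$ and infinite depth, they bound the time
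integral of the local energy by the squared $\dot H^{1/4}\times\dot H^{3/4}$ norms of
$(\eta,\psi)$ at $t=0$ and $t=T$. Their hypothesis is that the surface and the velocity stay
\emph{small} in a scale-invariant Sobolev-type norm on all of $[0,T]$. They also treat
finite depth and weak surface tension. The theory of global solutions is likewise a theory
of small data, see e.g.\ \cite{GMS,IP,IPT}, and smallness is assumed in the multiplier
proofs of observability and stabilization \cite{Al1,Al2,DZ}. For large waves there are exact
virial identities \cite{BO,AZ} and theorems excluding \emph{steady} solitary waves
\cite{IT,LN}. We know of no estimate of the local energy for unsteady waves of large
amplitude, in either dimension.

\subsection{Description of the main result}
We prove such estimates under any one of the following requirements.

\medskip\noindent\textbf{Condition 1}. $d=1$ and, on $[0,T]\times\R$,
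$$|\eta_x|\le L<2/\sqrt5 .$$

\medskip\noindent\textbf{Condition 2}. $d=1$, $\sigma>0$ and
$$E\le\ve_0\,\sigma^{3/2}g^{-1/2},$$
where $\ve_0\in(0,1)$ is an absolute constant, fixed in Section 5.

\medskip\noindent\textbf{Condition 3}. $d=2$ and, on $[0,T]\times\R^2$,
$$|\nabla\eta|\le L<1/\sqrt3 .$$
In this case we fix any $\beta\in(0,1)$ such that
\begin{equation}\label{beta}
L^2<\frac{4\beta^2}{(1+\beta)(1+5\beta)} .
\end{equation}

\medskip
The limiting inclinations in Conditions 1 and 3 are $41.81\ldots^\circ$ and $30^\circ$.
For comparison, the inclination of Stokes waves, up to the highest one, is less than
$31.15^\circ$, see \cite{Am}. These two conditions do not restrict the height, the curvature,
the velocity or the energy. Condition 2 concerns the initial data only and allows any slope.

The estimates involve the following lengths, speed and time:
$$\ell_0=(\sigma/g)^{1/2},\qquad \ell=\ell_0+(E/g)^{1/(d+2)},\qquad
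c_0=(g\sigma)^{1/4},\qquad \tau=(\ell/g)^{1/2}.$$
We also put $\mathcal N(t)=\|\eta(t)\|_{\dot H^{1/4}}\|\psi(t)\|_{\dot H^{3/4}}$.

\begin{theorem}\label{tm}
Let $(\eta,\psi)$ be a solution on $[0,T]$ with $E>0$, and let $x_0\in\R^d$.

{\rm(i)} Under Condition 1 or Condition 2, for every $r>0$,
\begin{equation}\label{main1}
\int_0^T\!\!\int_{|x-x_0|<r}e\,dx\,dt\le C\,(r+\ell)\,\big(\mathcal N(0)+\mathcal N(T)\big),
\end{equation}
and also
\begin{equation}\label{main2}
\int_0^T\!\!\int_{|x-x_0|<r}e\,dx\,dt\le C\,(r+\ell)\,E\times
\begin{cases}c_0^{-1},&\sigma>0,\\ (g\ell)^{-1/2}(1+T/\tau)^{1/5},&\sigma=0.\end{cases}
\end{equation}

{\rm(ii)} Under Condition 3,
\begin{equation}\label{main3}
\int_0^T\!\!\int_{\R^2}\frac{e\,dx\,dt}{(\ell+|x-x_0|)^{1-\beta}}\le C\,E\times
\begin{cases}c_0^{-1}(\ell+c_0T)^\beta,&\sigma>0,\\
(g\ell)^{-1/2}\ell^{\beta}(1+T/\tau)^{(1+2\beta)/3},&\sigma=0.\end{cases}
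\end{equation}
The constant $C$ depends only on $L$ and $\beta$. Under Condition 2 it is absolute.
\end{theorem}

\begin{corollary}\label{cor}
Let a solution be defined for all $t\ge0$. Suppose that one of Conditions 1--3 holds on
$[0,\infty)$, or that $d=1$, $g=0$, $\sigma>0$ and $\sup_t\|\eta(t)\|_{L_2}<\infty$. Then
$$\lim_{T\to\infty}\frac1T\int_0^T\!\!\int_{|x|<r}e\,dx\,dt=0\qquad\text{for every }r>0.$$
If, moreover, $\eta$ and $\nabla\psi$ are periodic in $t$, the water is at rest. In particular,
two-dimensional pure capillary waves admit no nontrivial time-periodic solution of finite
energy, whatever its amplitude and slope.
\end{corollary}

Inequality \eqref{main1} is the deep-water inequality of \cite{AIT1} without the smallness
hypothesis, for $r\ge\ell$. We do not recover the scale-invariant bound of \cite{AIT1} for
$r\ll\ell$, and we do not treat finite depth. As in \cite{AIT1}, the estimates are a priori:
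we do not claim that solutions exist globally or that a bound on the slope persists.
We do not know whether that bound can be removed for gravity waves.

The method is taken from the work of Kamotski and Maz'ya \cite{KM} on the linear problem
with a submerged body. They use Maz'ya's identity \cite{M} with multipliers whose values on
the water surface make the surface integral cancel. The vector fields are continued into
the water so that the quadratic form in $\nabla\phi$ has a sign, and the energy identity supplies
the missing derivative. We do the same at each instant in the moving domain. The surface
integral to be cancelled is that of $\eta N$, which the energy does not control.

Several other ingredients are known. The densities $\eta\nabla\psi$ and $\eta\psi$ and formula
\eqref{Ndiv} are used in \cite{Al1,Al2}; see also \cite{BO,AZ}. The second term of \eqref{Bq}
is adapted from the linear computation in \cite{AIT1}. The function \eqref{zeta} localizes a
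comparison of conjugate derivatives of the kind due to Horgan and Payne \cite{HP}. The
new step is to combine these so that the exact nonlinear identities act in a layer containing
the waves, while linearization is used only at depths much greater than their height.

\subsection{Plan of the paper}
Section 2 contains the integral identity. In Section 3 we introduce the weights and describe
the terms that can be neglected. A local form of the equipartition of energy is proved in
Section 4. The vector fields are chosen in Section 5, and the terms at $t=0$ and $t=T$ are
estimated in Section 6. Theorem \ref{tm} and Corollary \ref{cor} are proved in Section 7.

\section{\bf Integral identity}

For a bounded Lipschitz vector field $Z=(Z',Z_{d+1})$ on $\overline{\Omega(t)}$ put
$$Q_Z=\sum_{i,j=1}^{d+1}\partial_iZ_j\,\partial_i\phi\,\partial_j\phi
-\frac12\Big(\sum_{i=1}^{d+1}\partial_iZ_i\Big)|\nabla\phi|^2 .$$
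Since $\phi$ is harmonic, $Q_Z$ is the divergence of
$(Z\cdot\nabla\phi)\nabla\phi-\frac12|\nabla\phi|^2Z$. On the free surface
$\nabla\psi=u+v\nabla\eta$ and $N=\frac12|\nabla\phi|^2-vG$. Hence
\begin{equation}\label{rel}
\int_{\Omega(t)}Q_Z\,dx\,dy
=\int_{\R^d}\big(Z'\cdot(G\nabla\psi+N\nabla\eta)-Z_{d+1}N\big)\big|_{y=\eta}\,dx .
\end{equation}
There is no contribution from infinity because $\nabla\phi\in L_2$. Taking
$Z=(0,\omega(x))$ with arbitrary $\omega$, in $\Omega(t)$ and in a half-space contained in
it, we find
\begin{equation}\label{Ndiv}
N=\dv\int_{-\infty}^\eta vu\,dy,\qquad
\tfrac12(|u|^2-v^2)(x,y_0)=\dv\int_{-\infty}^{y_0}vu\,dy\quad(y_0<\inf\eta).
\end{equation}
Here and below $\dv$ acts in $x$, and integrals in $x$ are over $\R^d$ unless indicated.

\begin{lemma}\label{Lid}
Let $m(x)$ be a horizontal vector field, bounded together with its first and second derivatives,
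and put $D=\dv m$. Let $q_0(x)$ be bounded. If
\begin{equation}\label{bc}
Z=\big(m,\,(q_0-D)\eta\big)\qquad\text{for }y=\eta,
\end{equation}
then
\begin{multline}\label{id}
\frac d{dt}\int\eta\,m\cdot\nabla\psi\,dx-\int q_0\,\eta N\,dx
=\int_{\Omega(t)}Q_Z\,dx\,dy+\frac g2\int D\eta^2dx\\
+\sigma\int\Big(\sum_{i,j}\partial_im_j\,\nu_i\,\partial_j\eta
+D\big(\nu\cdot\nabla\eta-(J-1)\big)+\eta\,\nu\cdot\nabla D\Big)dx .
\end{multline}
\end{lemma}

\begin{proof}
By \eqref{ww}, the time derivative equals
$$\int G\,m\cdot\nabla\psi\,dx+\int(m\cdot\nabla\eta+D\eta)(N+g\eta-\sigma\dv\nu)\,dx .$$
After subtracting $\int q_0\eta N\,dx$, the terms containing $G$ and $N$ form the right-hand
side of \eqref{rel}. In the other terms we integrate by parts, using
$\sum_i\nu_i\partial_i\partial_j\eta=\partial_j(J-1)$.
\end{proof}

No time derivative of $Z$ occurs in \eqref{id}, so the continuation of \eqref{bc} into the
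water may depend on $\eta(t)$. We shall also use
\begin{equation}\label{nu}
|\nu|\le1,\qquad|\nu|^2\le2(J-1),\qquad \nabla\eta=\nu+(J-1)\nu,\qquad
\nu\cdot\nabla\eta=(1+J^{-1})(J-1).
\end{equation}

\section{\bf Estimates of remainders}

Let $A$ be the supremum of $|\eta|$ over $[0,T]\times\R^d$.

\begin{lemma}\label{LA}
Under Condition 1 or 3 we have $A\le C\ell$. Under Condition 2 we have
$A\le C\ve_0^{1/2}\ell_0$.
\end{lemma}

\begin{proof}
If $|\nabla\eta|\le1$, then $|\eta|\ge|\eta(x)|/2$ in the ball of radius $|\eta(x)|/2$ about $x$.
Thus $A^{d+2}\le CE/g$. Under Condition 2, \eqref{nu} gives
$$A^2\le\sup_t\int|\eta\eta_x|\,dx\le2E(g\sigma)^{-1/2}+AE/\sigma
\le2\ve_0\ell_0^2+\ve_0\ell_0A .\qedhere$$
\end{proof}

Let $\ve\in(0,1/2)$ be a small number and put
$$H=\ve^{-2}\ell,\qquad R=\ve^{-4}\ell .$$
Under Condition 2 we also put $\ve_0=\ve^8$ and $h_0=\ve^2\ell_0$. The letter $h$ will
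stand for $H$ or, under Condition 2, for either of $H$ and $h_0$. In all cases
\begin{equation}\label{Ah}
A\le C\ve^2h,\qquad h\le H=\ve^2R .
\end{equation}
Until $\ve$ is fixed in Section 5, the positive constants $C$ and $c$ do not depend on it.

Let $\Lambda=(-\Delta_x)^{1/2}$. We write $P_s$ both for $e^{-s\Lambda}$ and for its kernel,
a constant multiple of $s(s^2+|x|^2)^{-(d+1)/2}$. The kernels of $s\nabla P_s$, $s\Lambda P_s$
and $s^2\Lambda\nabla P_s$ are bounded in modulus by $CP_s$. Our weight is
$$w(x)=P_R(x)\quad(d=1),\qquad w(x)=(R^2+|x|^2)^{(\beta-1)/2}\quad(d=2),$$
and we set $\beta=0$ when $d=1$. In both cases $w\le R^{\beta-1}$, $R|\nabla w|\le Cw$ and
$P_Rw\le Cw$. For $d=2$ we have, more precisely,
\begin{equation}\label{Pw}
P_sw\le C(R^2+|x|^2+s^2)^{(\beta-1)/2},\qquad s>0 .
\end{equation}
Indeed, the maximal function of $w$ is at most $Cw$, and by rearrangement
$P_sw\le\int P_s(z)|z|^{\beta-1}dz=Cs^{\beta-1}$.

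For functions on $[0,T]\times\R^d$ put
$$[F]=\int_0^T\!\!\int w|F|\,dx\,dt,\qquad \tn f=[\,|f|^2]^{1/2},\qquad X=[e].$$
When $d=1$, the definition of $[F]$ includes the supremum over all translates of $w$, and the
statements below apply to each translate. The quantity to be estimated is $X$. It is finite,
since $X\le R^{\beta-1}TE$. Clearly
\begin{equation}\label{triv}
g\tn\eta^2\le2X,\qquad \sigma\tn\nu^2\le2X,\qquad \sigma\tn\eta\,\tn\nu\le2\ell_0X .
\end{equation}

A function $\omega(x)$ is called \emph{admissible} if $|\omega|+R|\nabla\omega|\le Cw$. We write
$F\approx F'$ if
$$\Big|\int_0^T\!\!\int\omega\,(F-F')\,dx\,dt\Big|\le C\ve X
\qquad\text{for all admissible }\omega .$$

\begin{lemma}\label{Lrem}
{\rm(a)} If $|K|\le P_s$ for some $s>0$, then $[K*F]\le C[F]$ and $\tn{K*f}\le C\tn f$.

{\rm(b)} If $[F]\le CHX$, then $\dv F\approx0$.

{\rm(c)} If $0<s\le2H$ and $\omega$ is admissible, then
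$$\Big|\int_0^T\!\!\int\omega\,(f_1P_sf_2-f_2P_sf_1)\,dx\,dt\Big|\le C\ve\,\tn{f_1}\,\tn{f_2}.$$
\end{lemma}

\begin{proof}
The first inequality in (a) follows from translation invariance if $d=1$ and from \eqref{Pw}
if $d=2$. The second follows from $|K*f|^2\le P_s|f|^2$. Assertion (b) is an integration by parts.

For $|z|\le R$ we have $|\omega(x+z)-\omega(x)|\le C|z|w(x)/R$, and for $|z|>R$ we have
$P_s(z)\le C(s/R)P_R(z)$. Since $P_Rw\le Cw$, it follows that
$$\int P_s(z)\,|\omega(x+z)-\omega(x)|\,dz\le C\frac HR\log\frac RH\;w(x)\le C\ve\,w(x).$$
The integral in (c) is the integral of $(\omega(x)-\omega(x'))P_s(x-x')f_1(x)f_2(x')$, so
Cauchy's inequality completes the proof.
\end{proof}

For $s\ge0$ let $\phi^s,u^s,v^s$ be the values of $\phi,u,v$ at $y=-A-s$. Then
$\phi^{s+s'}=P_s\phi^{s'}$, the same holds for $u$ and $v$, and
$v^s=\Lambda\phi^s=-\partial_s\phi^s$. Put
$$b=\int_{-A}^\eta v\,dy,\qquad j=\int_{-A}^\eta u\,dy .$$

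\begin{lemma}\label{Lrep}
For $s>0$,
\begin{gather}
P_s\psi=\phi^s+P_sb,\qquad P_sG=v^s-\dv P_sj,\label{rep}\\
b^2+|j|^2\le4Ak,\qquad |u^s|^2+|v^s|^2\le Cs^{-1}P_sk .\label{point}
\end{gather}
In particular, $\tn b+\tn j\le C(AX)^{1/2}$ and $\tn{u^s}+\tn{v^s}\le C(X/s)^{1/2}$.
\end{lemma}

\begin{proof}
We have $\psi=\phi^0+b$. Integration of $\dv u+v_y=0$ over $-A<y<\eta$ gives $G=v^0-\dv j$.
This proves \eqref{rep}. The first bound in \eqref{point} is Cauchy's inequality.
For $0<s'<s/2$ we have $P_{s-s'}\le CP_s$, and so
$|u^s|^2+|v^s|^2\le CP_s(|u^{s'}|^2+|v^{s'}|^2)$. It remains to average in $s'$.
\end{proof}

\section{\bf Estimate of the difference of kinetic and potential energies}

Equipartition of energy is usually derived from the density $\eta\psi$. The local energy does
not control the long-wave part of $\psi$, so we first consider
$$B_h=\eta\,(\psi-P_{2h}\psi).$$

\begin{lemma}\label{Lhigh}
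We have
\begin{equation}\label{high}
\partial_tB_h\approx\int_{-A-h}^\eta|\nabla\phi|^2dy-\eta N-g\eta(\eta-P_{2h}\eta)
-\sigma\nabla\eta\cdot(\nu-P_{2h}\nu).
\end{equation}
\end{lemma}

\begin{proof}
Put $\Psi=P_{2h}\psi$. By \eqref{ww},
$$\partial_tB_h=G(\psi-\Psi)+\eta\,(1-P_{2h})(-N-g\eta+\sigma\dv\nu).$$
By \eqref{Ndiv}, $N$ is the divergence of a field whose modulus is at most $k$. Hence
$[\eta P_{2h}N]\le CAh^{-1}X$, and $\eta P_{2h}N\approx0$ by \eqref{Ah}. The capillary term
differs from the last term of \eqref{high} by the divergence of $\sigma\eta(\nu-P_{2h}\nu)$.
This is negligible by \eqref{triv} and Lemma \ref{Lrem}(b).

It remains to treat $G(\psi-\Psi)$. Integrate the full divergence of $(\phi-\Psi)\nabla\phi$
over $-A-h<y<\eta$. This gives
\begin{equation}\label{green}
G(\psi-\Psi)=\int_{-A-h}^\eta|\nabla\phi|^2dy+I-\dv\int_{-A-h}^\eta(\phi-\Psi)u\,dy,
\end{equation}
where
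$$I=(\phi^h-\Psi)v^h-\nabla\Psi\cdot\Big(j+\int_0^hu^sds\Big).$$
By \eqref{rep}, in this layer $|\phi-\Psi|\le C(hk)^{1/2}+|P_{2h}b|$. The integral of $|u|$
across the layer is at most $C(hk)^{1/2}$. Thus Lemma \ref{Lrem}(b) applies to the last term of
\eqref{green}.

Next, $\phi^h-\Psi=\int_0^hv^{h+s}ds-P_{2h}b$ and $\nabla\Psi=u^{2h}+\nabla P_{2h}b$. By Lemma
\ref{Lrep}, each term of $I$ containing $b$ or $j$ has norm $[\,\cdot\,]$ at most
$C(A/h)^{1/2}X\le C\ve X$. Therefore
$$I\approx\int_0^h\big(v^hv^{h+s}-u^s\cdot u^{2h}\big)ds .$$
Write $v^{h+s}=P_{s/2}v^{h+s/2}$ and $u^{2h}=P_{h-s/2}u^{h+s/2}$, and use Lemma \ref{Lrem}(c)
to move these Poisson operators to the other factor. The error is at most
$C\ve X\int_0^h(sh)^{-1/2}ds\le C\ve X$. We obtain
$$I\approx\int_0^h\big(|v^{h+s/2}|^2-|u^{h+s/2}|^2\big)ds .$$
By \eqref{Ndiv}, the right-hand side is the divergence of a field whose modulus is at most
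$2hk$. Hence $I\approx0$.
\end{proof}

We now restore the long waves. Let $q(x,s)\ge0$, $s\ge H$, be smooth and nonincreasing in $s$,
and let $q_0=q(\cdot,H)$ be admissible. Put
\begin{equation}\label{Bq}
\cB_q(t)=\int q_0B_H\,dx+2\int_H^\infty\!\!\int q\;P_s\eta\;\Lambda P_s\psi\,dx\,ds .
\end{equation}
For the functions $q$ used below, the integral converges absolutely by Lemma \ref{LB}.

\begin{lemma}\label{Lequi}
We have
\begin{multline}\label{equi}
\cB_q\Big|_0^T\ge\int_0^T\!\!\int q_0\Big(\int_{-A-H}^\eta|\nabla\phi|^2dy-\eta N-g\eta^2
-\sigma\nu\cdot\nabla\eta\Big)dx\,dt\\
+2\int_0^T\!\!\int_H^\infty\!\!\int q\,|v^s|^2dx\,ds\,dt-C\ve X .
\end{multline}
\end{lemma}

\begin{proof}
Lemma \ref{Lrem} and \eqref{triv} give $g\eta P_{2H}\eta\approx g(P_H\eta)^2$. Since
$\ell_0\le\ve^2H$, they also give
$\sigma\nabla\eta\cdot P_{2H}\nu\approx-\sigma\eta\dv P_{2H}\nu\approx0$. By Lemma \ref{Lhigh},
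the first term of \eqref{Bq} therefore contributes, up to $C\ve X$, the first integral in
\eqref{equi} plus
\begin{equation}\label{extra}
g\int_0^T\!\!\int q_0(P_H\eta)^2dx\,dt .
\end{equation}

For the second term, \eqref{ww} and \eqref{rep} yield
\begin{align*}
\partial_t(P_s\eta\;\Lambda P_s\psi)
&=(v^s-\dv P_sj)(v^s+\Lambda P_sb)+P_s\eta\;\Lambda P_s(-g\eta-N+\sigma\dv\nu)\\
&=|v^s|^2+\tfrac g2\,\partial_s(P_s\eta)^2+F_s .
\end{align*}
We estimate the terms of $F_s$ containing $b$ or $j$ by Lemma \ref{Lrep}, the term containing
$N$ by \eqref{Ndiv} and $|P_s\eta|\le A$, and the capillary term by \eqref{triv}. The result is
$$[F_s]\le C\big(A^{1/2}s^{-3/2}+As^{-2}+\ell_0s^{-2}\big)X,\qquad
\int_H^\infty[F_s]\,ds\le C\ve X .$$
Finally, since $q\ge0$ and $\partial_sq\le0$, for every $S>H$ we have
$$\int_H^Sq\,\partial_s(P_s\eta)^2ds\ge-q_0(P_H\eta)^2 .$$
This loss is cancelled by \eqref{extra}. As $q\le Cw$, we obtain \eqref{equi} on letting
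$S\to\infty$.
\end{proof}

\section{\bf Estimate of the local energy}

\subsection{Waves of bounded slope}
Let $\chi$ be smooth and nonincreasing, with $\chi=1$ on $[0,1]$ and $\chi=0$ on $[2,\infty)$.
Let $\rho\ge R$ and $a\in(3/8,1/2)$. For $d=1$ we allow $\rho=\infty$ and put
\begin{equation}\label{m1}
W=w,\qquad m=\chi(|x|/\rho)\int_0^xw\,dx',\qquad q=a\chi(|x|/\rho)\,w,\qquad p=1 .
\end{equation}
For $d=2$ we write $s=-A-y$ and put
$$\cR=\big(R^2+|x|^2+(s-H)_+^2\big)^{1/2},\qquad W=\cR^{\beta-1},\qquad
\theta=(1-\beta)(1-R^2/\cR^2),$$
\begin{equation}\label{m2}
m=\chi(\cR/\rho)Wx\,\big|_{s=H},\qquad q=a\chi(\cR/\rho)W(2-\theta),\qquad
p=\frac\beta{1+\beta}.
\end{equation}
In both cases $q$ satisfies the assumptions of Lemma \ref{Lequi}. Condition 1 and
inequality \eqref{beta} take the same form,
\begin{equation}\label{Lp}
L^2<\frac{4p^2}{4p+1}.
\end{equation}
Define
$$\cM(t)=\int\eta\,m\cdot\nabla\psi\,dx+\cB_q(t),\qquad \cM_*=|\cM(0)|+|\cM(T)| .$$
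For $d=1$, $\cM_*$ includes the supremum over simultaneous translates of $w$, $m$ and $q$.

\begin{lemma}\label{Lslope}
Let Condition 1 or 3 hold. One can choose $a$ and $\ve$, depending only on $L$ and $\beta$,
so that
\begin{equation}\label{X1}
X\le C\big(\cM_*+\rho^{\beta-1}TE\big).
\end{equation}
\end{lemma}

\begin{proof}
1. \emph{The vector field.} Put $H'=A+H$. In the layer $-H'\le y\le\eta$ let
\begin{equation}\label{zeta}
\zeta=H'\,\frac{y-\eta}{H'+\eta}.
\end{equation}
Then $\zeta=0$ on the free surface and $\zeta=-H'$ at $y=-H'$. By \eqref{Ah},
$$\zeta_y=1+O(\ve^2),\qquad
|\nabla_x\zeta|=\frac{H'(H'+y)}{(H'+\eta)^2}|\nabla\eta|\le L+C\ve^2 .$$
In the layer we take
$$Z=\big(m,\ (q_0-D)y+\lambda D\zeta\big),\qquad\lambda=\frac{4p+1}{4p+2}.$$
Let $z(x)$ be the vertical component of this field at $y=-H'$. For $y<-H'$ we take
$Z=Y+(0,z(x))$, where
$$Y=(m,0)\quad(d=1),\qquad Y=\chi(\cR/\rho)\,W\,(x,\ s-H)\quad(d=2).$$
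The field $Z$ is bounded and Lipschitz, and it satisfies \eqref{bc}.

Integrate \eqref{id} in time and add \eqref{equi}. The integrals of $q_0\eta N$ cancel.
What remains is an integral over the water, with integrand $Q_Z+q_0|\nabla\phi|^2$ in the layer
and $Q_Z+2qv^2$ below it, together with the surface terms containing $g$ and $\sigma$.

Some of these terms contain a derivative of $D$ or $q_0$; they include $Q_{(0,z)}$ and
$\sigma\eta\,\nu\cdot\nabla D$. Since $\ell_0\le H=\ve^2R$, their total is at most
$C\ve^2X+C\rho^{\beta-1}TE$. We omit them from now on. Call \emph{inner} the region
$|x|<\rho$ if $d=1$, and $\cR<\rho$ if $d=2$. Outside it, $W$ and all remaining coefficients
are $O(\rho^{\beta-1})$, so that part contributes $O(\rho^{\beta-1}TE)$.

In the inner region
\begin{equation}\label{inner}
q_0=aD,\qquad w\le D\le2w,\qquad (\partial_im_j)\ge pD\,\mathrm{Id}.
\end{equation}
For $d=1$ this is clear. For $d=2$ it follows from $D=w(2-\theta)$,
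$(\partial_im_j)\ge w(1-\theta)\,\mathrm{Id}$ and $0\le\theta\le1-\beta$.

2. \emph{The layer.} By \eqref{inner}, the integrand is at least $D$ times
$$p|u|^2+\big(a-\tfrac12-C\ve^2\big)|\nabla\phi|^2
+\tfrac12(a-1+\lambda)(v^2-|u|^2)-\lambda L|u||v| .$$
For $a=1/2$ and $\ve=0$ this expression equals
$$\frac{p(4p+1)|u|^2+pv^2-(4p+1)L|u||v|}{4p+2},$$
which is positive definite precisely when \eqref{Lp} holds. Thus, for $a$ close to $1/2$ and
small $\ve$, the integrand is at least $cw|\nabla\phi|^2$.

3. \emph{Below the layer.} For $d=1$,
$$Q_Y+2qv^2=w\big(\tfrac12u^2+(2a-\tfrac12)v^2\big)\ge\tfrac14w|\nabla\phi|^2 .$$
For $d=2$ we have $\partial_y(Wx)+\nabla_x(W(s-H))=0$, so $Q_Y$ contains no products of $u$
and $v$. Direct calculation gives
$$\frac{Q_Y}W=\frac12\Big(1+(1-\beta)\frac{|x|^2-(s-H)^2}{\cR^2}\Big)|u|^2
-(1-\beta)\frac{(x\cdot u)^2}{\cR^2}-\frac{3-\theta}2\,v^2 .$$
Using $(x\cdot u)^2\le|x|^2|u|^2$, we obtain
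$$Q_Y+2qv^2\ge W\Big(\frac{1-\theta}2-2(1-2a)\Big)|\nabla\phi|^2
\ge\frac\beta4W|\nabla\phi|^2$$
if $a$ is close to $1/2$. We fix $a<1/2$ suitable for both Steps 2 and 3.

4. \emph{The surface.} The gravity terms add up to $\frac12(1-2a)Dg\eta^2$. By \eqref{nu} and
\eqref{inner}, the capillary terms are at least
$$\sigma D(J-1)\big((p+1-a)(1+J^{-1})-1\big)\ge p\,\sigma D(J-1).$$
The last inequality holds because $a<1/2$ and, by \eqref{Lp}, $J<2p+1$.

5. \emph{Conclusion.} We have shown that
\begin{equation}\label{almost}
c\int_0^T\!\Big(\int_{\Omega(t)}W|\nabla\phi|^2dx\,dy+\int w(e-k)\,dx\Big)dt
\le\cM_*+C\ve X+C\rho^{\beta-1}TE .
\end{equation}
For $d=1$ the supremum of the left-hand side over translates is at least $cX$. For $d=2$ we
have $W=w$ above $y=-A$, and \eqref{Pw} gives, for $s>0$,
$$\int w\,(|u^{2s}|^2+|v^{2s}|^2)\,dx\le\int(P_sw)(|u^s|^2+|v^s|^2)\,dx
\le C\int W(|u^s|^2+|v^s|^2)\,dx .$$
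Integrating in $s$, we see that the left-hand side of \eqref{almost} is again at least $cX$.
Since $X<\infty$, a sufficiently small $\ve$ gives \eqref{X1}.
\end{proof}

\subsection{Waves of arbitrary slope}
The restriction $a<1/2$ above was imposed by gravity. With $a>2/3$ the form in the layer
would be positive without the term $\lambda D\zeta$, and hence for any slope. When
$\sigma>0$ we can use such a value at lengths much smaller than $\ell_0$.

Let $d=1$, $m=\int_0^xw\,dx'$ and $q=\frac38w$. Under Condition 2 we define
$$\cM(t)=\int\eta\,m\,\psi_x\,dx+\cB_q(t)+\frac38\int wB_{h_0}\,dx,$$
and $\cM_*$ as before.

\begin{lemma}\label{Lsmall}
There is an absolute constant $\ve$ such that Condition 2, with $\ve_0=\ve^8$, implies
$X\le C\cM_*$.
\end{lemma}

\begin{proof}
1. We first simplify \eqref{high} for $h=h_0$. By \eqref{nu} and $|\eta|\le A$, for $z>0$,
$$|\eta(x+z)-\eta(x)|^2\le2z\int_x^{x+z}\nu^2dx'+4A\int_x^{x+z}(J-1)\,dx' .$$
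Together with \eqref{triv}, this gives, for all real $z$,
$$g^{1/2}\tn{\eta(\cdot+z)-\eta}\le CX^{1/2}\min\{1,(|z|+A)/\ell_0\}.$$
The integral of the minimum against $P_{2h_0}(z)$ is at most $C\ve^2\log(1/\ve)$. Hence
$$g\eta(\eta-P_{2h_0}\eta)\approx0 .$$
Further, $|P_{2h_0}\nu|\le Ch_0^{-1/2}\|\nu\|_{L_2}\le C(E/(\sigma h_0))^{1/2}\le C\ve^3$. By
\eqref{nu} and Lemma \ref{Lrem}(c),
$$\sigma\eta_xP_{2h_0}\nu\approx\sigma\nu P_{2h_0}\nu\approx\sigma(P_{h_0}\nu)^2 .$$
Therefore
\begin{equation}\label{h0}
\partial_tB_{h_0}\approx\int_{-A-h_0}^\eta|\nabla\phi|^2dy-\eta N-\sigma\nu\eta_x
+\sigma(P_{h_0}\nu)^2 .
\end{equation}

2. Apply Lemma \ref{Lid} with $\frac34w$ in place of $q_0$ and with $Z=(m,w\mu(y))$. Here $\mu$
is continuous, $\mu(0)=0$, and $\mu'$ equals $-\frac14$, $1$ and $0$ in the regions
$$y>-A-h_0,\qquad -A-H<y<-A-h_0,\qquad y<-A-H,$$
respectively. Condition \eqref{bc} holds and $|\mu|\le CH$ in the water. Add \eqref{equi}, and
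add \eqref{h0} integrated against $\frac38w$. The integrals of $w\eta N$ cancel, and the terms
containing $w'$ are $O(\ve^2X)$. In the three regions the remaining integrand equals $w$ times
$$\tfrac{11}8u^2+\tfrac18v^2,\qquad \tfrac38u^2+\tfrac38v^2,\qquad \tfrac12u^2+\tfrac14v^2 .$$
The surface terms are at least $w$ times
$$\tfrac18g\eta^2+\sigma\big(\tfrac54\nu\eta_x-(J-1)\big)\ge\tfrac14(e-k).$$
Taking the supremum over translates, we get $\frac14X\le\cM_*+C\ve X$. It remains to fix $\ve$
small.
\end{proof}

\section{\bf Estimates of the terms at the initial and final times}

From now on $\ve$ is fixed, so that $H$ and $R$ are comparable with $\ell$. The estimates of
this section concern a fixed time, and $\|\cdot\|_n$ is the norm in $L_n$. We read $\rho^\beta$
as $1$ when $d=1$. Note that $|m|+R|\nabla m|\le C\rho^\beta$.

\begin{lemma}\label{LB}
The terms of $\cM$ other than $\int\eta\,m\cdot\nabla\psi\,dx$ converge absolutely and are
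bounded by $C\rho^\beta E(g\ell)^{-1/2}$.
\end{lemma}

\begin{proof}
We have $\|\eta\|_2^2\le2E/g$ and $\psi-P_{2h}\psi=b-P_{2h}b+\int_0^{2h}v^sds$. By \eqref{rep} and
\eqref{point},
$$\|\psi-P_{2h}\psi\|_2\le C(hE)^{1/2},\qquad
\|\Lambda P_s\psi\|_2\le C(E/s)^{1/2}\quad(s\ge H/2).$$
Since $w\le R^{\beta-1}$, the terms containing $B_h$ obey the stated bound.

Consider the second term of \eqref{Bq}. For $d=1$ we use $\int q\,dx\le1$ and
$\|P_sf\|_\infty\le Cs^{-1/2}\|P_{s/2}f\|_2$ in both factors. For $d=2$ we use
$q\le C\rho^\beta/s$ and Cauchy's inequality. In either case the integral in $x$ is at most
$C\rho^\beta Eg^{-1/2}s^{-3/2}$. Integration over $s>H$ completes the proof.
\end{proof}

\begin{lemma}\label{Lmom}
Under any of Conditions 1--3,
$$|\cM|\le C\rho^\beta E\times
\begin{cases}c_0^{-1},&\sigma>0,\\ (g\ell)^{-1/2}(\rho/\ell)^{d/4},&\sigma=0.\end{cases}$$
\end{lemma}

\begin{proof}
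Since $c_0^2=g\ell_0\le g\ell$ and $\rho\ge\ell$, Lemma \ref{LB} leaves only the first term of
$\cM$. Let $F\in H^1(\Omega(t);\R^d)$ have trace $\eta m$. Apply the divergence theorem to the
field $(-vF,\,F\cdot u)$. Since $u_y=\nabla_xv$, we get
\begin{equation}\label{ext}
\Big|\int\eta\,m\cdot\nabla\psi\,dx\Big|
=\Big|\int_{\Omega(t)}(F_y\cdot u-v\dv F)\,dx\,dy\Big|\le CE^{1/2}\|\nabla_{x,y}F\|_2 .
\end{equation}

1. Let $\sigma=0$, so that $|\nabla\eta|\le1$. Take
$F=m\operatorname{sgn}\eta\,(|\eta|+y-\eta)_+$. Its gradient is $O(\rho^\beta)$ and vanishes
outside a set of measure at most
$$\int_{|x|<2\rho}|\eta|\,dx\le C\rho^{d/2}(E/g)^{1/2}=C(\rho/\ell)^{d/2}E/(g\ell).$$
Now \eqref{ext} gives the result.

2. Let $\sigma>0$ and $|\nabla\eta|\le1$. Take
\begin{equation}\label{F}
F=m\eta\,\big(1+(y-\eta)/\ell_0\big)_+ .
\end{equation}
Then
\begin{equation}\label{Fb}
\|\nabla_{x,y}F\|_2^2\le C\rho^{2\beta}\big(\ell_0\|\nabla\eta\|_2^2+\ell_0^{-1}\|\eta\|_2^2\big)
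\le C\rho^{2\beta}E/c_0^2 .
\end{equation}

3. Let Condition 2 hold. Put $\eta_*(x)=\inf_{x'}(\eta(x')+|x-x'|)$. Then $-A\le\eta_*\le\eta$
and $|\eta_*'|\le1$. The open set $O=\{\eta_*<\eta\}$ is bounded, because $\eta$ and $\eta_x$ tend
to zero at infinity. On a component $(x_1,x_2)$ of $O$,
$$\eta_*(x)=\min\{\eta(x_1)+x-x_1,\ \eta(x_2)+x_2-x\}.$$
Hence the variation of $\eta$ over this component is at least $x_2-x_1$. By Jensen's inequality
the mean of $J$ over it is at least $\sqrt2$. Thus $|O|\le CE/\sigma$. Almost everywhere outside
$O$ we have $\eta_x=\eta_*'$, and so $|\eta_*'|^2\le C(J-1)$ there. Since $A\le C\ell_0$, it follows that
$$\|\eta_*'\|_2^2\le CE/\sigma,\qquad \|\eta_*\|_2^2\le\|\eta\|_2^2+A^2|O|\le CE/g .$$
For $y\le\eta_*$ define $F$ by \eqref{F} with $\eta_*$ in place of $\eta$; the bound \eqref{Fb}
holds there. For $\eta_*<y<\eta$ put $F=my$. On this last set the gradient of $F$ is bounded,
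and the area is at most $2A|O|\le CE/c_0^2$. Again \eqref{ext} gives the result.
\end{proof}

\begin{lemma}\label{LN}
If $d=1$ and $\rho=\infty$, then $|\cM(t)|\le C\mathcal N(t)$.
\end{lemma}

\begin{proof}
The indicator function of a half-line is a multiplier in $\dot H^{1/4}(\R)$. The function $m$ is
a constant plus an average of such indicators. Hence $|\int\eta m\psi_x\,dx|\le C\mathcal N$.
By the embedding $\dot H^{1/4}\subset L_4$,
$$\Big|\int wB_h\,dx\Big|\le\|w\|_4\|\eta\|_4\|\psi-P_{2h}\psi\|_2\le C(h/R)^{3/4}\mathcal N .$$
Finally, for $\alpha>0$, Schur's test gives
$$\int_0^\infty s^{2\alpha-1}\|P_sf\|_\infty^2\,ds
\le C\iint\frac{|\hat f(\xi)||\hat f(\xi')|}{(|\xi|+|\xi'|)^{2\alpha}}\,d\xi\,d\xi'
\le C\|f\|_{\dot H^{1/2-\alpha}}^2 .$$
We use this with $f=\eta$, $\alpha=1/4$ and with $f=\Lambda\psi$, $\alpha=3/4$. By Cauchy's
inequality the second term of \eqref{Bq} is at most $C\mathcal N$.
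\end{proof}

\section{\bf Proof of the main result}

\begin{proof}[Proof of Theorem \ref{tm}]
By translation we may take $x_0=0$.

(i) We have $w\ge(2\pi R)^{-1}$ on $[-R,R]$. Covering $(-r,r)$ by translates of this interval,
we obtain
\begin{equation}\label{cover}
\int_0^T\!\!\int_{|x|<r}e\,dx\,dt\le C(r+R)X .
\end{equation}
Lemma \ref{Lslope} with $\rho=\infty$, or Lemma \ref{Lsmall}, gives $X\le C\cM_*$. Now Lemma
\ref{LN} yields \eqref{main1}, and Lemma \ref{Lmom} yields \eqref{main2} for $\sigma>0$.

For $\sigma=0$ and either value of $d$, Lemmas \ref{Lslope} and \ref{Lmom} give
$$X\le C\rho^\beta E(g\ell)^{-1/2}\Big(\Big(\frac\rho\ell\Big)^{d/4}
+\frac T\tau\,\frac\ell\rho\Big).$$
With $\rho=R(1+T/\tau)^{4/(4+d)}$ this becomes
\begin{equation}\label{grav}
X\le CE(g\ell)^{-1/2}\ell^\beta(1+T/\tau)^{(d+4\beta)/(4+d)} .
\end{equation}
For $d=1$ and $\beta=0$, \eqref{cover} and \eqref{grav} complete the proof of \eqref{main2}.

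(ii) The left-hand side of \eqref{main3} is at most $CX$. For $\sigma=0$ we use \eqref{grav}.
For $\sigma>0$, Lemmas \ref{Lslope} and \ref{Lmom} give
$X\le CE(\rho^\beta c_0^{-1}+\rho^{\beta-1}T)$, and we take $\rho=R+c_0T$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
Under Conditions 1--3, the right-hand sides of \eqref{main2} and \eqref{main3} are $o(T)$,
which gives the limit.

Let $d=1$, $g=0$, $\sigma>0$ and $K=\sup_t\|\eta(t)\|_2^2<\infty$. Choose an auxiliary number
$\gamma>0$. Define $\ell_0$, $c_0$ and the density $e_\gamma$ with $\gamma$ in place of $g$, and put
$E_\gamma=E+\gamma K/2$ and $X=[e_\gamma]$. For small $\gamma$ we have
$E_\gamma\le\ve_0\sigma^{3/2}\gamma^{-1/2}$, which is Condition 2. Conservation of energy was used
above only through the bound $\int e\,dx\le E$. Hence all estimates of remainders and of $\cM$
remain valid with $\gamma$, $e_\gamma$ and $E_\gamma$.

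The only change is that the gravity terms are absent from the identities. The lower bound in
the proof of Lemma \ref{Lsmall} therefore lacks the term $\frac18w\gamma\eta^2$. We add it to
both sides and use $w\le R^{-1}$. This gives
$$X\le CE_\gamma(\gamma\sigma)^{-1/4}+C\gamma KT/R ,$$
with an absolute constant $C$. Since $R\to\infty$ as $\gamma\to0$, we may assume $R\ge r$. Then
\eqref{cover} shows that
$$\limsup_{T\to\infty}\frac1T\int_0^T\!\!\int_{|x|<r}e\,dx\,dt\le C\gamma K ,$$
and we let $\gamma\to0$.

For a time-periodic solution, $K$ is finite and the limit equals the mean of the local energy
over one period. It vanishes for every $r$, so $E=0$.
\end{proof}

\end{document}
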